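\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\mathcal O}
\newcommand{\tp}{\mathsf T}
\newcommand{\tO}{\widetilde\Omega}

\title[The modified Lax--Phillips conjecture for generic obstacles]{The modified Lax--Phillips conjecture for generic disconnected obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet resonances of smooth obstacles in $\R^n$ that have a bouncing ball trajectory, as every disconnected obstacle does. Outside a meager set of such obstacles, some horizontal strip contains infinitely many resonances, with positive upper linear density. This proves the generic case of Ikawa's modified Lax--Phillips conjecture for this class, with no convexity, analyticity, hyperbolicity or non-eclipse assumption. The same conclusion holds for almost every member of an explicit one-parameter deformation, in which the trajectory may graze the boundary.
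\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

This paper gives lower bounds on the number of scattering resonances near the real axis for obstacles of arbitrary shape. Resonances describe the oscillation and decay of waves, and a basic question is whether trapped billiard trajectories force some of them to stay close to the real axis; see \cite{LP89} and \cite{DZ19}.

An \emph{obstacle} is the closure $\Ob\subset\R^n$, $n\geq2$, of a bounded open set with $C^\infty$ boundary such that $\Omega=\R^n\setminus\Ob$ is connected. We consider the poles of the Dirichlet resolvent $(-\Delta_\Omega-\lambda^2)^{-1}$, continued from $\Im\lambda>0$ across the positive real axis. These are the resonances, and we count them with multiplicity:
$$
\mathcal N_\Ob(r,N)=\#\{\lambda:\ 1<\Re\lambda<r,\ \Im\lambda>-N\}.
$$
Lax and Phillips \cite{LP89} conjectured that every trapping obstacle has resonances converging to the real axis. Ikawa \cite{I83} showed that this fails for two strictly convex bodies. In that case the resonances in a strip lie near a lattice (see also G\'erard \cite{G88}), whose top row is
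\begin{equation}
\label{e:ikawa}
\lambda_k=\frac{\pi k}{L}-i\,\frac{\log\Lambda}{4L}+o(1).
\end{equation}
Here $L$ is the distance between the bodies and $\Lambda=\prod_\mu\max(1,|\mu|)$, where $\mu$ runs over the eigenvalues of the linearized Poincar\'e map $\mathcal P$ of the trapped trajectory. Ikawa \cite[p.~212]{I90a} then proposed the \emph{modified Lax--Phillips conjecture}: for a trapping obstacle there is an $N$ such that $\mathcal N_\Ob(r,N)\to\infty$. He stated it for odd $n$; see \cite{CP22} for even $n$.

Stable trapping produces such resonances through quasimodes \cite{TZ98}. For unstable trapping the main case studied is a union of strictly convex bodies under the non-eclipse condition, which rules out grazing closed trajectories. The Neumann problem was treated there by Ikawa \cite{I90a} and Petkov \cite{P02}. For the Dirichlet problem the terms of the wave trace have both signs and may cancel. In this setting the conjecture was proved for small balls by Ikawa \cite{I90b}, for small bodies by Stoyanov \cite{S09}, and for real analytic bodies by Chaubet--Petkov \cite{CP22}. The last paper shows that $\mathcal N_\Ob(r,N)\neq O(r^\delta)$ for each $\delta<1$, with a width $N$ that tends to infinity as $\delta\to1$. For smooth bodies, Petkov \cite{P26} recently deduced the conjecture from a separation property of the length spectrum which is not known to be generic. Schenck \cite{Sc18} has related results on manifolds.

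These arguments use all closed trajectories of a given large length. A general obstacle has trapped trajectories that graze the boundary, glide along it, or are degenerate, and no description of the wave trace for long times is available. Our results use one closed trajectory and assume nothing about the others.

A \emph{bouncing ball trajectory} is a segment $\gamma\subset\overline\Omega$ of positive length whose endpoints lie on $\partial\Ob$ and which is perpendicular to $\partial\Ob$ at both of them. The other points of $\gamma\cap\partial\Ob$ are its \emph{grazing points}. A disconnected obstacle always has a bouncing ball trajectory, namely a shortest segment from one component to the rest. We will establish the bound
\begin{equation}
\label{e:LP}
\limsup_{r\to\infty}\frac{\mathcal N_\Ob(r,N)}{r}>0,
\end{equation}
which is stronger than the conjecture. Let $\mathcal X$ be the Baire space of smooth embeddings of a fixed obstacle into $\R^n$, with the $C^\infty$ topology. We identify an embedding with its image.

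\begin{theo}
\label{t:generic}
There is a meager set $\mathcal M\subset\mathcal X$ such that every $\Ob\in\mathcal X\setminus\mathcal M$ with a bouncing ball trajectory satisfies \eqref{e:LP} for some $N$. In particular, the modified Lax--Phillips conjecture holds for generic disconnected obstacles in every dimension.
\end{theo}

This follows from a more precise statement, for which we need some notation. Put $m=n-1$ and choose Euclidean coordinates $x=(s,y)\in\R\times\R^m$ with $\gamma=[0,L]\times\{0\}$. Near the endpoints the boundary is given by
\begin{equation}
\label{e:mirrors}
s=-\tfrac12S_-y\cdot y+O(|y|^3),\qquad s=L+\tfrac12S_+y\cdot y+O(|y|^3),
\end{equation}
with symmetric matrices $S_\pm$. Suppose that $\gamma$ has finitely many grazing points $(s_j,0)$, where $0=s_0<s_1<\dots<s_J<s_{J+1}=L$ and $1\leq j\leq J$. Their orders of contact are arbitrary. Let $(0,n_j)$ be the unit normal at $(s_j,0)$ pointing into $\Omega$, and let $H_j=\{y\in\R^m:y\cdot n_j>0\}$. The second variation of length along $\gamma$ is the quadratic form
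\begin{equation}
\label{e:E}
E(y_0,\dots,y_{J+1})=\tfrac12S_-y_0\cdot y_0+\sum_{j=0}^J\frac{(y_{j+1}-y_j)^2}{2(s_{j+1}-s_j)}+\tfrac12S_+y_{J+1}\cdot y_{J+1}.
\end{equation}
If $E$ is positive definite, as it is when $S_\pm>0$, let $T$ be the operator on $L^2(\R^m)$ with the positive kernel
$$
T(y_{J+1},y_0)=\prod_{j=0}^J\big(2\pi(s_{j+1}-s_j)\big)^{-m/2}\int_{H_1\times\dots\times H_J}e^{-E}\,dy_1\cdots dy_J .
$$
We define a decay rate in two cases:
\begin{equation}
\label{e:nu}
\nu(\Ob,\gamma)=\begin{cases}(4L)^{-1}\log\Lambda&\text{if }J=0,\\ -L^{-1}\log\|T\|&\text{if }J\geq1\text{ and }E\text{ is positive definite.}\end{cases}
\end{equation}
Lemma \ref{l:psi} constructs an explicit smooth convex function $\psi$ whose minimum set is $\gamma$. We deform the obstacle by setting
$$
\Ob_\epsilon=\{x+\epsilon\nabla\psi(x):x\in\Ob\},\qquad\epsilon\geq0 .
$$
The segment $\gamma$ is a bouncing ball trajectory of every $\Ob_\epsilon$, with the same grazing points.

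\begin{theo}
\label{t:ae}
Let $\gamma$ be a bouncing ball trajectory of an obstacle $\Ob$ with finitely many grazing points.
\begin{enumerate}
\item For almost every $\epsilon>0$, the obstacle $\Ob_\epsilon$ satisfies \eqref{e:LP} for some $N$.
\item For almost every $\epsilon>0$ at which $\nu(\Ob_\epsilon,\gamma)$ is defined, $\Ob_\epsilon$ satisfies \eqref{e:LP} for every $N>\nu(\Ob_\epsilon,\gamma)$.
\end{enumerate}
\end{theo}

The example of two strictly convex bodies shows that neither the width in (2) nor the power of $r$ in \eqref{e:LP} can be improved in general. Both go beyond \cite{CP22} also for convex bodies without eclipse. We do not prove the conjecture for every obstacle, and \S\ref{s:difficulties} describes what is left out.

Our treatment of grazing points follows an idea of Kangabire \cite{K26}. That paper computes a regularized trace of the classical billiard flow near a closed trajectory that grazes once. The half of the Poincar\'e section that hits the boundary contributes nothing, and the half that misses it contributes a positive amount. We prove a version of this for waves, where the regularization consists in making $\epsilon$ complex. For $\Im\epsilon>0$ all trajectories other than $\gamma$ are damped. At each grazing point only the half-space $H_j$ is transmitted, and the resulting trace is a positive fraction of the usual one (Proposition \ref{p:trace}). Since it is not zero, there is a row of eigenvalues like \eqref{e:ikawa}. The depth of the spectrum below the real axis is superharmonic in $\epsilon$, so on average it is no larger for real $\epsilon$.

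Several other ingredients are borrowed. Deformation along the gradient of a convex function comes from complex scaling \cite{SZ91}, \cite[\S4.5]{DZ19}. Passing from complex to real parameters by subharmonicity goes back to Herman \cite{H83}, and was brought to the counting of resonances by Christiansen \cite{C05}. Our limit operator is of the type used by Fox--Li \cite{FL61} for optical resonators. Gaussian integrals over orthants occur in the physics of forward diffraction \cite{BPS00}.

\medskip
\noindent\textbf{Organization of the paper.} \S\ref{s:setup} constructs the deformation and the operators $P_\epsilon$. In \S\ref{s:limit} we find their high frequency limit for $\Im\epsilon>0$, and in \S\ref{s:trace} we compute the traces of the limit operator. Both theorems are proved in \S\ref{s:real}. The limitations of the method are discussed in \S\ref{s:difficulties}.

\section{Setup}
\label{s:setup}

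The product $v\cdot w$ of complex vectors is bilinear, and $v^2=v\cdot v$. We write $A^\tp$ for the transpose of a matrix or an operator, $\spr$ for the spectral radius, and $D_s=-i\partial_s$, $D_Y=-i\nabla_Y$. Covectors are written $\xi=(\sigma,\eta)\in\R\times\R^m$, and
$$
d(x)=\min(1,\dist(x,\gamma)).
$$

\subsection{The deformation}

\begin{lemm}
\label{l:psi}
There is a smooth convex function $\psi$ on $\R^n$ such that:
\begin{enumerate}
\item $\psi=\frac12a(s)|y|^2+O(|y|^4)$ near $\gamma$, where $a>0$ and $aa''>2(a')^2$;
\item $\psi''(x)\xi\cdot\xi\geq c\,(d(x)^2|\xi|^2+|\eta|^2)$ for some $c>0$ and all $x\in\overline\Omega$, $\xi\in\R^n$;
\item $\nabla\psi(x)=x$ for large $|x|$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $\delta>0$ so that $[-\delta,0)\times\{0\}$ and $(L,L+\delta]\times\{0\}$ lie in the interior of $\Ob$, and put $x_-=(-\delta,0)$, $x_+=(L+\delta,0)$. Let $b(s)$ be smooth and of linear growth, with $b=0$ on $[-\delta,L+\delta]$ and $b''>0$ elsewhere. Set
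$$
\psi_1=|x-x_-|+|x-x_+|-L-2\delta+b(s),
$$
where the two distances are replaced by smooth convex functions in small balls about $x_\pm$ inside $\Ob$.

Then (1) holds for $\psi_1$ with $1/a=(s+\delta)(L+\delta-s)/(L+2\delta)$, since $(1/a)''<0$ is equivalent to $aa''>2(a')^2$. This inequality says that
\begin{equation}
\label{e:posform}
\tfrac12a''|y|^2+2a'y\cdot\eta+a|\eta|^2\quad\text{is positive definite in }(y,\eta),
\end{equation}
which gives (2) near $\gamma$. At points of $\overline\Omega$ off the $s$-axis, the Hessians of the two distances have different one-dimensional kernels. At points of $\overline\Omega\setminus\gamma$ on the axis we have $b''>0$. Hence $\psi_1''>0$ on $\overline\Omega\setminus\gamma$.

Finally let $\psi_2=\frac12|x|^2-C$ with $C$ large, and let $\varrho$ be a smooth convex function with $\varrho(t)=|t|$ for $|t|\geq1$. The function $\psi=\frac12(\psi_1+\psi_2+\varrho(\psi_1-\psi_2))$ equals $\psi_1$ near $\Ob\cup\gamma$ and $\psi_2$ near infinity. Its Hessian dominates a convex combination of $\psi_1''$ and $\psi_2''$.
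\end{proof}

For $\epsilon\geq0$ the map $I+\epsilon\nabla\psi$ is the gradient of a uniformly convex function, so it is a diffeomorphism of $\R^n$. Put $\alpha(s)=1+\epsilon a(s)$. Near $\gamma$ the map is
$$
(s,y)\mapsto(s+\tfrac12\epsilon a'(s)|y|^2,\ \alpha(s)y)+O(|y|^3).
$$
Thus $\gamma$ is a bouncing ball trajectory of $\Ob_\epsilon$ with the same $s_j$ and $H_j$, and the matrices in \eqref{e:mirrors} become
\begin{equation}
\label{e:Seps}
S_-(\epsilon)=\frac{S_--\epsilon a'(0)I}{\alpha(0)^2},\qquad S_+(\epsilon)=\frac{S_++\epsilon a'(L)I}{\alpha(L)^2}.
\end{equation}

\subsection{Complex values of the parameter}

We first flatten the boundary at the endpoints of $\gamma$. Cutting off the two graphs in \eqref{e:mirrors}, we obtain a diffeomorphism $\Psi$ of $\R^n$, equal to the identity outside small neighborhoods of the endpoints, such that
$$
\Psi(s,y)=\big(s+\tfrac12B_0(s)y\cdot y+O(|y|^3),\ y\big),\qquad B_0(0)=-S_-,\quad B_0(L)=S_+,
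$$
and such that $\tO=\Psi^{-1}(\Omega)$ is $\{s>0\}$ near $(0,0)$ and $\{s<L\}$ near $(L,0)$.

Take a ball about the origin which contains $\Ob$ and outside which $\nabla\psi=x$. Let $\psi_\infty$ be a smooth radial function that vanishes near this ball and satisfies $0\leq\psi_\infty''\leq\frac12$, with $\nabla\psi_\infty=x/4$ for large $|x|$. Fix $\ell>0$ and put
$$
\mathcal D=\Big\{\epsilon\in\mathbb C:\ 0<\Re\epsilon<\ell,\ \ 0<\Im\epsilon<\frac1{4\sup\|\psi''\|}\Big\},
\qquad
\Theta=(I+\epsilon\nabla\psi+i\nabla\psi_\infty)\circ\Psi .
$$
We pull back $-\Delta$ by $\Theta$ and conjugate by $g=(\det\Theta')^{1/2}$, where $\Theta'$ is the Jacobian matrix. The result is
$$
P_\epsilon=-\Div(G\nabla)+V,\qquad G=(\Theta'^\tp\Theta')^{-1},\qquad V=g^{-1}\Div(G\nabla g),
$$
acting on $L^2(\tO)$ with domain $H^2\cap H^1_0$. The function $V$ is smooth and compactly supported. With $B(s)=B_0(s)+\epsilon a'(s)I$ we have, near $\gamma$,
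\begin{equation}
\label{e:Theta}
\Theta(s,y)=\big(s+\tfrac12B(s)y\cdot y,\ \alpha(s)y\big)+O(|y|^3).
\end{equation}

We use the complex scaling theorem in the following form (\cite{SZ91}, \cite[\S4.5]{DZ19}, and \cite{Sj97} for all dimensions). Let $F$ be smooth, convex and radial. Suppose that $F$ vanishes near a ball containing the obstacle and that $\nabla F=x\tan\theta$ for large $|x|$, where $0<\theta<\pi/2$. For $-\theta<\arg\lambda<\pi/2$, the number $\lambda^2$ lies in the spectrum of the Dirichlet realization of $-\Delta$ on the contour $\{x+i\nabla F(x)\}$ if and only if $\lambda$ is a resonance. It is then an isolated eigenvalue of the same finite multiplicity.

\begin{lemm}
\label{l:P}
The map $\epsilon\mapsto P_\epsilon\in\mathcal L(H^2\cap H_0^1,L^2)$ is holomorphic near $\overline{\mathcal D}$, and the following hold.
\begin{enumerate}
\item There are $c,C_0>0$ such that for $\epsilon\in\overline{\mathcal D}$ we have $\Spec P_\epsilon\subset\{\Im z\leq C_0\}$ and, on $\tO$,
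\begin{equation}
\label{e:diss}
\Re G\,\xi\cdot\xi\geq c|\xi|^2,\qquad-\Im G\,\xi\cdot\xi\geq c\,(\Im\epsilon)\,(d^2|\xi|^2+|\eta|^2),\qquad\xi\in\R^n.
\end{equation}
\item There is $\theta>0$ such that for $\epsilon\in[0,\ell]$ and $|\arg\lambda|<\theta$, we have $\lambda^2\in\Spec P_\epsilon$ if and only if $\lambda$ is a resonance of $\Ob_\epsilon$.
\item Near $\gamma$ we have $G\xi\cdot\xi=\sigma^2+q_s(\sigma y,\eta)$ up to terms of order at least three in $(y,\eta)$, where
$$
q_s(y,\eta)=\alpha^{-2}(\eta-By)^2-2\alpha^{-1}\alpha'\,y\cdot(\eta-By)-B'y\cdot y .
$$
\end{enumerate}
\end{lemm}

\begin{proof}
The matrices $\psi''$ and $\psi_\infty''$ commute, because $\psi''=I$ on $\supp\psi_\infty$. Hence $A=I+\epsilon\psi''+i\psi''_\infty$ is diagonal in a real orthonormal basis. Its eigenvalues $z$ satisfy $1\leq\Re z\leq C$ and $0\leq\Im z\leq\frac34$. So $G$ and $g$ are well defined and holomorphic in $\epsilon$, and
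$$
\Re A^{-2}\geq c,\qquad-\Im A^{-2}\geq c\,(\Im\epsilon)\psi''.
$$
Since $\Psi$ fixes $\gamma$ and $\Psi'=I+O(d)$, it changes the form $d^2|\xi|^2+|\eta|^2$ by a bounded factor. Thus Lemma \ref{l:psi}(2) gives \eqref{e:diss}. In particular $P_\epsilon$ is the operator of a closed sectorial form on $H_0^1$. Its spectrum lies in the closure of its numerical range, on which $\Im z\leq\sup|V|$.

For real $\epsilon$ the set $\Theta(\tO)$ is the scaling contour for $\Ob_\epsilon$ with $F(x)=(1+\epsilon)\psi_\infty(x/(1+\epsilon))$. This proves (2).

For (3), write $\xi=\Theta'^\tp(\hat\sigma,\hat\eta)$, so that $G\xi\cdot\xi=\hat\sigma^2+\hat\eta^2$. By \eqref{e:Theta},
$$
\sigma=(1+\tfrac12B'y\cdot y)\hat\sigma+\alpha'y\cdot\hat\eta+O(|y|^3|\xi|),\qquad
\eta=\hat\sigma By+\alpha\hat\eta+O(|y|^2|\xi|).
$$
Hence $\hat\eta=\alpha^{-1}(\eta-\sigma By)$ up to terms of second order in $(y,\eta)$, and $\hat\sigma=\sigma-\frac12\sigma B'y\cdot y-\alpha'y\cdot\hat\eta$ up to terms of third order. Squaring gives (3).
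\end{proof}

\section{High Frequency Limit and Grazing Points}
\label{s:limit}

Throughout this section $\epsilon\in\mathcal D$ is fixed, so $\Im\epsilon>0$, and constants may depend on $\epsilon$. We put
$$
h=\frac{L}{\pi k}\quad(k\in\mathbb N),\qquad M_h=M_h(\epsilon)=\frac{h^2P_\epsilon-1}{2h},
$$
and study the spectrum of $M_h$ in bounded sets as $h\to0$.

\subsection{The limit operator}

Let $Q(s)$ be the Weyl quantization of $q_s$ on $\R^m_Y$:
$$
Q=\alpha^{-2}(D_Y-BY)^2-2\alpha^{-1}\alpha'\Big(Y\cdot(D_Y-BY)+\frac m{2i}\Big)-B'Y\cdot Y .
$$
Put $Q_+=Q$ and $Q_-=Q^\tp$, so that $Q_\pm$ quantizes $q_s(\pm y,\eta)$. Let $\mathcal H=\{v\in L^2(\R^m):Yv,\nabla v\in L^2\}$. By \eqref{e:diss} and Lemma \ref{l:P}(3) we have $-\Im q_s\geq c(|y|^2+|\eta|^2)$ for $0\leq s\leq L$. A nonnegative quadratic form is a sum of squares of real linear forms, so its Weyl quantization is nonnegative. Therefore
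$$
-\Im\langle Q_\pm v,v\rangle\geq c\|v\|_{\mathcal H}^2 .
$$

Thus the equation $(D_s+\frac12Q_+)v=0$ is parabolic for increasing $s$. By the standard variational theory, a solution in $L^2_s\mathcal H$ on an interval is continuous in $L^2$ up to the endpoints and is determined by its initial value. The solution operators $U(s,s')$, $s\geq s'$, are contractions on $L^2$. Likewise $(-D_s+\frac12Q_-)v=0$ is parabolic for decreasing $s$. The bilinear pairing between solutions of the two equations is constant, so the solution operator of the second one from $s$ down to $s'$ is $U(s,s')^\tp$. Define
$$
W_\epsilon=U(L,s_J)\,\mathbf 1_{H_J}\,U(s_J,s_{J-1})\cdots\mathbf 1_{H_1}\,U(s_1,0),\qquad K_\epsilon=W_\epsilon^\tp W_\epsilon .
$$
Lemma \ref{l:kernel} below shows that $U(s,s')$ is Hilbert--Schmidt for $s>s'$. So $K_\epsilon$ is a trace class contraction.

\subsection{Away from the trajectory}

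Let $\|w\|_{H_h^1}^2=\|w\|^2+\|h\nabla w\|^2$, and let $H_h^{-1}$ be the dual of $H^1_0(\tO)$ with this norm. We call a sequence $w=w_h\in H_0^1(\tO)$ a \emph{quasimode} if
$$
\|w\|_{H_h^1}=O(1),\qquad\|(h^2P_\epsilon-1)w\|_{H_h^{-1}}=O(h).
$$
Pairing with $\beta\bar w$, where $\beta$ is real, bounded and Lipschitz, gives
\begin{equation}
\label{e:energy}
\int\beta\,G\,h\nabla w\cdot h\nabla\bar w-\int\beta|w|^2+h\int(G\,h\nabla w\cdot\nabla\beta)\,\bar w=O(h)\|\beta w\|_{H_h^1}.
\end{equation}

\begin{lemm}
\label{l:concentration}
Every quasimode satisfies
\begin{gather}
\label{e:conc}
\|d\,w\|+\|d\,h\nabla w\|+\|h\nabla_yw\|=O(h^{1/2}),\\
\label{e:Gw}
G\,h\nabla w=(h\partial_sw,0)+O_{L^2}(h^{1/2}).
\end{gather}
\end{lemm}

\begin{proof}
The imaginary part of \eqref{e:energy} with $\beta=1$, together with \eqref{e:diss}, bounds the last two terms of \eqref{e:conc}. The real part with $\beta=d^2$ then bounds the first. Finally $G(1,0)=(1,0)+O(d)$ by Lemma \ref{l:P}(3), which gives \eqref{e:Gw}.
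\end{proof}

Until the end of the proof of Proposition \ref{p:compact} we consider the following situation. We are given $f\in C_c^\infty((0,s_1)\times\R^m)$, a sequence of values $h\to0$, numbers $\zeta_h\to\zeta\in\mathbb C$, and functions $u=u_h\in H^2\cap H^1_0$ with
\begin{equation}
\label{e:seq}
\|u\|=O(1),\qquad(M_h-\zeta_h)u=h^{-m/4}e^{-is/h}f(s,y/\sqrt h)+o_{L^2}(1).
\end{equation}
By elliptic regularity $h\nabla u$ and $h^2\nabla^2u$ are bounded in $L^2$, and $u$ is a quasimode. We extend functions by zero outside $\tO$ and use the unitary rescaling $\tilde u(s,Y)=h^{m/4}u(s,\sqrt h\,Y)$. After passing to a subsequence,
$$
e^{\mp is/h}\tilde u\rightharpoonup v_\pm\quad\text{weakly in }L^2((0,L)\times\R^m).
$$
By \eqref{e:conc} we have $v_\pm\in L^2((0,L);\mathcal H)$. Since $e^{\mp is/h}hD_s=(hD_s\pm1)e^{\mp is/h}$, also
\begin{equation}
\label{e:wpm}
w_\pm:=\tfrac12e^{\mp is/h}(\tilde u\pm hD_s\tilde u)\rightharpoonup v_\pm,\qquad\tilde u=e^{is/h}w_++e^{-is/h}w_- .
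\end{equation}

Near a grazing point we can write $\tO=\{\rho>0\}$, where
\begin{equation}
\label{e:rho}
\rho(s,y)=\rho(s,0)+n_j\cdot y+O(|s-s_j||y|+|y|^2),\qquad\rho(s,0)\geq0=\rho(s_j,0).
\end{equation}
Consequently, for small $h$ the rescaled domain contains any given compact subset of
$$
\mathcal U=\big((0,L)\times\R^m\big)\setminus\bigcup_{j=1}^J\{s=s_j,\ Y\cdot n_j\leq0\}.
$$
For $\varphi\in C_c^\infty(\mathcal U)$, Lemma \ref{l:P}(3) gives, in the rescaled variables,
$$
M_h(e^{\pm is/h}\varphi)=e^{\pm is/h}(\pm D_s+\tfrac12Q_\pm)\varphi+O_{L^2}(h^{1/2}).
$$
Since $M_h^\tp=M_h$, testing \eqref{e:seq} against these functions yields
\begin{equation}
\label{e:limit}
(D_s+\tfrac12Q_+-\zeta)v_+=0,\qquad(-D_s+\tfrac12Q_--\zeta)v_-=f\qquad\text{in }\mathcal U .
\end{equation}
In particular $v_\pm$ are continuous in $L^2(\R^m)$ on each interval $(s_j,s_{j+1})$, with one-sided limits at its endpoints. It remains to relate these limits and to show that no mass is lost.

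\subsection{Transversal reflections}

\begin{lemm}
\label{l:ends}
We have $v_++v_-=0$ at $s=0$ and at $s=L$. Let $I\subset[0,L]\setminus\{s_1,\dots,s_J\}$ be a closed interval and $\mathbb B\subset\R^m$ a ball. If $v_+=v_-=0$, then $\tilde u\to0$ in $L^2(I\times\mathbb B)$.
\end{lemm}

\begin{proof}
For small $h$ the interior of $I\times\mathbb B$ lies in the rescaled domain. By Lemma \ref{l:P}(3), the blocks $h^{-1}(G^{ss}-1)$, $h^{-1/2}G^{sy}$ and $G^{yy}$ are bounded there, with all their derivatives in $(s,Y)$. The functions $(hD_s)^l\tilde u$, $l\leq2$, are bounded in $L^2$. Hence \eqref{e:seq} shows that
$$
D_sw_\pm=\pm\frac1{2h}e^{\mp is/h}(h^2D_s^2-1)\tilde u\quad\text{is bounded in }L^2(I;H^{-2}(\mathbb B)).
$$
By the Arzel\`a--Ascoli theorem, $w_\pm\to v_\pm$ in $C(I;H^{-3}(\mathbb B))$. The Dirichlet condition and $e^{2iL/h}=1$ give $w_++w_-=0$ at $s=0$ and $s=L$, which proves the first claim.

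If $v_\pm=0$, then $\tilde u\to0$ in $L^2(I;H^{-3}(\mathbb B))$ by \eqref{e:wpm}. It is bounded in $L^2(I;H^1(\mathbb B))$ by \eqref{e:conc}, and interpolation proves the second claim.
\end{proof}

\subsection{Grazing points}

The next lemma is the counterpart for waves of the splitting of the Poincar\'e section in \cite{K26}. The part of the wave that misses the boundary passes unchanged, and the part that hits it is lost.

\begin{lemm}
\label{l:grazing}
For $1\leq j\leq J$ and small $\delta>0$,
\begin{gather}
\label{e:nonconc}
\limsup_{h\to0}\int_{|s-s_j|<\delta}|u|^2\leq C\delta,\\
\label{e:jump}
v_+(s_j+0)=\mathbf 1_{H_j}v_+(s_j-0),\qquad v_-(s_j-0)=\mathbf 1_{H_j}v_-(s_j+0).
\end{gather}
\end{lemm}

\begin{proof}
\textbf{Step 1:} Separating the two directions of travel.

The vector $\partial_s$ is tangent to the boundary at $(s_j,0)$. So there is a smooth compactly supported real vector field $Z$, tangent to $\partial\tO$, whose $s$-component is $1$ near that point. Put
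$$
u_\pm=\tfrac12(u\mp ihZu)\in H_0^1(\tO).
$$
These are quasimodes, because
$$
(h^2P_\epsilon-1)hZu=hZ(h^2P_\epsilon-1)u+h[h^2P_\epsilon,Z]u=O_{H_h^{-1}}(h).
$$
On a fixed thin slab $|s-s_j|<\delta_0$ the $s$-component of $Z$ is $1+O(d)$. There \eqref{e:conc} gives
\begin{equation}
\label{e:upm}
u_\pm=\tfrac12(u\pm hD_su)+O_{L^2}(h^{1/2}),
\end{equation}
and hence $e^{\mp is/h}\tilde u_\pm\rightharpoonup v_\pm$ in the slab.

Let $\varphi\in H_0^1$ be supported in the slab and bounded in $H_h^1$. By \eqref{e:Gw} and the equation for $u$, we have $\langle hD_su,hD_s\varphi\rangle=\langle u,\varphi\rangle+O(h^{1/2})$. Together with \eqref{e:upm} this gives
\begin{equation}
\label{e:oneway}
\langle hD_su_\pm,\varphi\rangle=\langle u_\pm,hD_s\varphi\rangle=\pm\langle u_\pm,\varphi\rangle+O(h^{1/2}).
\end{equation}

\noindent\textbf{Step 2:} A flux identity.

Let $\beta=b(s)\chi(y/\sqrt h)$, where $b$ and $\chi$ are smooth with values in $[0,1]$, $b'$ is supported in the slab, and $\nabla\chi$ is bounded. We apply \eqref{e:energy} to $w=u_\pm$, divide by $h$, and take imaginary parts. The first term gives $-\mathcal E$, where
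$$
\mathcal E=h^{-1}\int\beta\,(-\Im G)\,h\nabla u_\pm\cdot h\nabla\bar u_\pm,\qquad0\leq\mathcal E\leq C.
$$
The upper bound is the case $\beta=1$ of \eqref{e:energy}. By \eqref{e:Gw}, the third term gives
$$
\Re\langle hD_su_\pm,(\partial_s\beta)u_\pm\rangle+O(\|bu_\pm\|)+o(1).
$$
The real part of \eqref{e:energy} with weight $b^2$ shows that $\|b\,h\nabla u_\pm\|\leq C\|bu_\pm\|+o(1)$, and this controls the right-hand side. Using \eqref{e:oneway} with $\varphi=(\partial_s\beta)u_\pm$, we arrive at
\begin{equation}
\label{e:flux}
\pm\int(\partial_s\beta)|u_\pm|^2=\mathcal E+O(\|bu_\pm\|)+o(1).
\end{equation}
The implied constant does not depend on $b$, and $o(1)$ refers to $h\to0$ with $b,\chi$ fixed.

Take $\chi=1$ and $b$ nondecreasing, with $b'\geq1/(4\delta)$ for $|s-s_j|<\delta$. Then \eqref{e:flux} gives \eqref{e:nonconc} for $u_+$ and $u_-$, and therefore for $u=u_++u_-$.

\noindent\textbf{Step 3:} The two half-spaces.

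On $H_j$ the functions $v_\pm$ have no jump at $s_j$, since \eqref{e:limit} holds across $\{s_j\}\times H_j$.

Now let $\chi$ have compact support in $\{Y\cdot n_j<0\}$. Let $b$ be supported in $|s-s_j|<\delta$, equal to $1$ near $s_j$, and monotone on each side of $s_j$. By \eqref{e:rho}, the set $\{s_j\}\times\sqrt h\supp\chi$ lies in the interior of the obstacle for small $h$. Therefore
$$
\beta=\mathbf 1_{\{\pm(s-s_j)>0\}}\,b(s)\chi(y/\sqrt h)
$$
is smooth on the closure of $\tO$, and Step 2 applies to it without change. For this weight $\pm\partial_s\beta\leq0$. Since $\mathcal E\geq0$ and $\limsup\|bu_\pm\|\leq C\sqrt\delta$, the identity \eqref{e:flux} and weak lower semicontinuity give
$$
\int_{\pm(s-s_j)>0}|b'(s)|\int\chi(Y)|v_\pm(s,Y)|^2\,dY\,ds\leq C\sqrt\delta .
$$
On each side of $s_j$ the function $|b'|$ has integral one. Letting $\delta\to0$, we get $\chi v_\pm(s_j\pm0)=0$. This proves \eqref{e:jump}.
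\end{proof}

\subsection{Convergence of the spectrum}

\begin{prop}
\label{p:compact}
Under \eqref{e:seq} we have
\begin{equation}
\label{e:monodromy}
(I-e^{2iL\zeta}K_\epsilon)\,v_-(0)=i\int_0^{s_1}e^{i\zeta s}U(s,0)^\tp f(s,\cdot)\,ds .
\end{equation}
If $f=0$ and $I-e^{2iL\zeta}K_\epsilon$ is invertible, then $\|u\|\to0$ along the chosen subsequence.
\end{prop}

\begin{proof}
By \eqref{e:limit} and \eqref{e:jump}, we have $v_+(L)=e^{iL\zeta}W_\epsilon v_+(0)$, and $v_-(0)-e^{iL\zeta}W_\epsilon^\tp v_-(L)$ equals the right-hand side of \eqref{e:monodromy}. The boundary conditions of Lemma \ref{l:ends} now give \eqref{e:monodromy}.

Under the additional assumptions $v_-(0)=0$, so $v_+=v_-=0$ by uniqueness. By \eqref{e:conc}, the mass of $u$ outside $[0,L]\times\{|y|\leq A\sqrt h\}$ is at most $CA^{-2}$ for small $h$. Lemma \ref{l:ends} and \eqref{e:nonconc} then give $\limsup\|u\|^2\leq CA^{-2}+C\delta$ for all large $A$ and small $\delta$.
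\end{proof}

\begin{prop}
\label{p:eigen}
If $e^{-2iL\zeta_0}$ is an eigenvalue of $K_\epsilon$, then $\dist(\zeta_0,\Spec M_h)\to0$ as $h\to0$.
\end{prop}

\begin{proof}
Suppose not. Then, along a subsequence, a closed disc about $\zeta_0$ does not meet $\Spec M_h$. Since $K_\epsilon$ is compact, we can shrink the disc so that $I-e^{2iL\zeta}K_\epsilon$ is invertible on its boundary circle.

The resolvents $(M_h-\zeta)^{-1}$ are uniformly bounded on this circle. Indeed, otherwise there would be a sequence \eqref{e:seq} with $f=0$ and $\|u\|=1$, contrary to Proposition \ref{p:compact}. By the maximum principle they are also uniformly bounded at $\zeta_0$.

Hence for every $f\in C_c^\infty((0,s_1)\times\R^m)$ there is a sequence \eqref{e:seq} with $\zeta_h=\zeta_0$. So the right-hand side of \eqref{e:monodromy} always lies in the range of $I-e^{2iL\zeta_0}K_\epsilon$. Take $f=b(s)\varphi(Y)$, where $\int b=1$ and $b\geq0$ concentrates at $s=0$. The right-hand side then converges weakly to $i\varphi$, so the range is dense. This contradicts the Fredholm alternative.
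\end{proof}

\section{Regularized Trace}
\label{s:trace}

Proposition \ref{p:eigen} is useful only if $K_\epsilon$ has a nonzero eigenvalue. We obtain one by computing traces.

\begin{lemm}
\label{l:kernel}
For $\epsilon\in\mathcal D$ and $s>s'$, the operator $U(s,s')$ has the kernel
\begin{gather*}
\Big(\frac{\alpha(s)\alpha(s')}{2\pi i(s-s')}\Big)^{m/2}e^{i\Phi(Y,Y')},\\
\Phi=\tfrac12B(s)Y\cdot Y-\tfrac12B(s')Y'\cdot Y'+\frac{(\alpha(s)Y-\alpha(s')Y')^2}{2(s-s')}.
\end{gather*}
Moreover $\Phi=\Phi_0+\epsilon\Phi_1+\epsilon^2\Phi_2$, where the $\Phi_l$ are real quadratic forms independent of $\epsilon$, $\Phi_1$ is positive definite, and $\Phi_2\geq0$. In particular $\Im\Phi$ is positive definite.
\end{lemm}

\begin{proof}
We have $\Phi_2=|a(s)Y-a(s')Y'|^2/(2(s-s'))$. If $Y(t)$ is the affine path from $Y'$ at $t=s'$ to $Y$ at $t=s$, then
$$
\Phi_1=\Big[\tfrac12a'|Y(t)|^2+a\,Y(t)\cdot\dot Y\Big]_{s'}^s=\int_{s'}^s\Big(\tfrac12a''|Y(t)|^2+2a'Y(t)\cdot\dot Y+a|\dot Y|^2\Big)dt .
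$$
By \eqref{e:posform} this form is positive definite, and it is at least $c|Y-Y'|^2/(s-s')$. Also $\Im\Phi=(\Im\epsilon)(\Phi_1+2\Phi_2\Re\epsilon)$.

If $w(s,X)$ is entire in $X$ and solves $(D_s+\frac12D_X^2)w=0$, then by the chain rule $\alpha^{m/2}e^{\frac i2BY\cdot Y}w(s,\alpha Y)$ solves $(D_s+\frac12Q)v=0$. Taking for $w$ the free Schr\"odinger kernel, we see that the stated kernel solves this equation in $(s,Y)$ for $s>s'$. It is dominated by a multiple of a heat kernel. The substitution $Y'=Y+\sqrt{s-s'}\,X$ and dominated convergence show that the corresponding operator tends strongly to the identity as $s\downarrow s'$. By uniqueness it equals $U(s,s')$.
\end{proof}

Let $E_\epsilon(Y_0,\dots,Y_{J+1})$ be the sum of the phases $\Phi$ over the intervals $[s_j,s_{j+1}]$. It is the form \eqref{e:E} with the matrices \eqref{e:Seps}, evaluated at $y_j=\alpha(s_j)Y_j$. By Lemma \ref{l:kernel},
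\begin{equation}
\label{e:large}
E_\epsilon\text{ is positive definite for all large real }\epsilon .
\end{equation}
Multiplying the kernels, we find for $\epsilon\in\mathcal D$ and $l\geq1$ that
\begin{equation}
\label{e:traceint}
\tr K_\epsilon^l=i^{-e_l}c_\epsilon^{2l}\int_{\mathcal C_l}e^{iE_{\epsilon,l}(Y)}\,dY,\qquad
c_\epsilon=\prod_{j=0}^J\Big(\frac{\alpha(s_j)\alpha(s_{j+1})}{2\pi(s_{j+1}-s_j)}\Big)^{m/2}.
\end{equation}
Here $E_{\epsilon,l}$ is the sum of $2l$ copies of $E_\epsilon$, one for each passage along $\gamma$. Consecutive copies share an endpoint variable, cyclically. The cone $\mathcal C_l\subset\R^{2e_l}$, where $e_l=lm(J+1)$, has one factor $\R^m$ for each reflection and one factor $H_j$ for each passage through $(s_j,0)$.

The linearized Poincar\'e map of $\gamma$ in $\Ob_\epsilon$, computed by ignoring the grazing points, is conjugate to
$$
\mathcal P_\epsilon=\begin{pmatrix}2I+2LS_+(\epsilon)&-I\\I&0\end{pmatrix}\begin{pmatrix}2I+2LS_-(\epsilon)&-I\\I&0\end{pmatrix}.
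$$
We use this formula for complex $\epsilon$ too. Hill's formula \cite{BT10} states that the Hessian matrix $\mathbf H$ of
$$
\sum_{j\in\mathbb Z/2l\mathbb Z}\Big(\frac{(y_{j+1}-y_j)^2}{2L}+S_jy_j\cdot y_j\Big),\qquad S_j=S_-(\epsilon),\,S_+(\epsilon)\text{ alternately},
$$
satisfies
\begin{equation}
\label{e:hill}
\det(L\mathbf H)=\pm\det(I-\mathcal P_\epsilon^l).
\end{equation}
This is a polynomial identity in $S_\pm$, so it holds for complex symmetric matrices as well.

\begin{prop}
\label{p:trace}
Let $\epsilon_0\in(0,\ell)$, and let $\epsilon\to\epsilon_0$ within $\mathcal D$.
\begin{enumerate}
\item If $E_{\epsilon_0}$ is positive definite, then for every $l\geq1$
$$
\tr K_\epsilon^l\longrightarrow\frac{p_l}{|\det(I-\mathcal P_{\epsilon_0}^l)|^{1/2}},\qquad
p_l=\frac{\int_{\mathcal C_l}e^{-E_{\epsilon_0,l}}}{\int_{\R^{2e_l}}e^{-E_{\epsilon_0,l}}}\in(0,1].
$$
\item If $\nu(\Ob_{\epsilon_0},\gamma)$ is defined, then
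$$
\liminf\spr K_\epsilon\geq e^{-2L\nu(\Ob_{\epsilon_0},\gamma)}>0 .
$$
\end{enumerate}
\end{prop}

The factor $p_l$ plays the part of the factor $\frac12$ in the trace formula of \cite{K26}.

\begin{proof}
\textbf{Case 1:} Assume that $E_{\epsilon_0}$ is positive definite.

For $\epsilon\in\mathcal D$ close to $\epsilon_0$, both the real and the imaginary part of $E_{\epsilon,l}$ are positive definite. If $\Re z>0$ and $\Im z>0$, then
$$
\int_0^\infty e^{izt^2}t^{2e_l-1}dt=i^{e_l}\int_0^\infty e^{-zt^2}t^{2e_l-1}dt .
$$
Because $\mathcal C_l$ is a cone, polar coordinates turn \eqref{e:traceint} into
\begin{equation}
\label{e:rotated}
\tr K_\epsilon^l=c_\epsilon^{2l}\int_{\mathcal C_l}e^{-E_{\epsilon,l}}=\tr\,(T_\epsilon^\tp T_\epsilon)^l,
\end{equation}
where $T_\epsilon$ has the kernel $c_\epsilon\int_{H_1\times\dots\times H_J}e^{-E_\epsilon}\,dY_1\cdots dY_J$. This operator is Hilbert--Schmidt and depends continuously on $\epsilon$ in a complex neighborhood of $\epsilon_0$.

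At $\epsilon=\epsilon_0$ substitute $y_j=\alpha(s_j)Y_j$. If $\mathcal C_l$ is replaced by the whole space, the variables at the grazing points can be integrated out using the semigroup property of the heat kernel. By \eqref{e:hill} the result is $|\det(I-\mathcal P_{\epsilon_0}^l)|^{-1/2}$. This proves (1).

Since \eqref{e:rotated} holds for all $l$, the operators $K_\epsilon$ and $T_\epsilon^\tp T_\epsilon$ have the same Fredholm determinant and hence the same spectral radius. The spectral radius is continuous on compact operators, and $T_{\epsilon_0}$ has a real kernel. So $\spr K_\epsilon\to\|T_{\epsilon_0}\|^2>0$. The same substitution shows that $T_{\epsilon_0}$ differs from the operator $T$ of $\Ob_{\epsilon_0}$ by unitary dilations on the two sides. This proves (2) when $J\geq1$.

\noindent\textbf{Case 2:} Assume that $J=0$.

Now \eqref{e:traceint} is a Gaussian integral over the whole space. The factors $\alpha(0)$ and $\alpha(L)$ in $c_\epsilon$ cancel those in the determinant of the Hessian of $E_{\epsilon,l}$, and \eqref{e:hill} gives
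$$
|\tr K_\epsilon^l|=|\det(I-\mathcal P_\epsilon^l)|^{-1/2}\geq2^{-m}\Lambda_\epsilon^{-l/2}.
$$
Here $\Lambda_\epsilon$ is the product of $\max(1,|\mu|)$ over the eigenvalues $\mu$ of $\mathcal P_\epsilon$. Since $|\tr K_\epsilon^l|\leq\|K_\epsilon\|_{\tr}\|K_\epsilon^{l-1}\|$, we get $\spr K_\epsilon\geq\Lambda_\epsilon^{-1/2}$. The right-hand side is continuous in $\epsilon$, which proves (2) when $J=0$.
\end{proof}

\section{Resonances of the Real Obstacles}
\label{s:real}

For $R\geq1$ and $h=L/(\pi k)$ with $k$ large, define
$$
\phi_{k,R}(\epsilon)=R\log\frac{\dist(iR,\Spec M_h(\epsilon))}{R},\qquad
\phi_R(\epsilon)=\liminf_{k_0\to\infty}\frac1{k_0}\sum_{k_0<k\leq2k_0}\phi_{k,R}(\epsilon).
$$
For large $R$, the function $\phi_{k,R}$ approximates the depth of the spectrum below the real axis. Lemma \ref{l:P}(1) gives
\begin{equation}
\label{e:lower}
\phi_{k,R}\geq-C/k\quad\text{on }\overline{\mathcal D},\qquad\text{and hence }\phi_R\geq0 .
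\end{equation}
Let $\omega_z$ be the harmonic measure of the rectangle $\mathcal D$ at the point $z\in\mathcal D$.

\begin{lemm}
\label{l:average}
If $z\in\mathcal D$ and $\spr K_z>0$, then
$$
\int_{(0,\ell)}\phi_R\,d\omega_z\leq-\frac{\log\spr K_z}{2L}+\frac2{L^2R}.
$$
\end{lemm}

\begin{proof}
By Lemma \ref{l:P}, for each large $k$ the resolvent $(M_h(\epsilon)-iR)^{-1}$ is holomorphic in a neighborhood of $\overline{\mathcal D}$. Its spectral radius is $1/\dist(iR,\Spec M_h(\epsilon))$. Vesentini's theorem \cite{V68} says that the logarithm of the spectral radius of a holomorphic family of bounded operators is subharmonic. Thus $\phi_{k,R}$ is superharmonic near $\overline{\mathcal D}$, and by \eqref{e:lower}
$$
\phi_{k,R}(z)\geq\int_{\partial\mathcal D}\phi_{k,R}\,d\omega_z\geq\int_{(0,\ell)}\phi_{k,R}\,d\omega_z-C/k .
$$

Put $\nu_*=-(2L)^{-1}\log\spr K_z\geq0$. An eigenvalue of $K_z$ of largest modulus can be written as $e^{-2iL\zeta_0}$, with $\Im\zeta_0=-\nu_*$ and $|\Re\zeta_0|\leq\pi/(2L)$. Proposition \ref{p:eigen} gives
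$$
\limsup_{k\to\infty}\phi_{k,R}(z)\leq R\log\frac{|iR-\zeta_0|}R\leq|iR-\zeta_0|-R\leq\nu_*+\frac2{L^2R}.
$$
It remains to average over $k_0<k\leq2k_0$ and apply Fatou's lemma, which \eqref{e:lower} permits.
\end{proof}

\begin{lemm}
\label{l:count}
Let $\epsilon\in(0,\ell)$. If $\phi_R(\epsilon)\leq N_1<N_2$ and $N>R(e^{N_2/R}-1)$, then
$$
\limsup_{r\to\infty}\frac{\mathcal N_{\Ob_\epsilon}(r,N)}r\geq\frac L{2\pi}\cdot\frac{1-N_1/N_2}{2+LRe^{N_2/R}} .
$$
\end{lemm}

\begin{proof}
By \eqref{e:lower} and Markov's inequality, there is a sequence $k_0\to\infty$ for which at least $(1-N_1/N_2-o(1))k_0$ of the integers $k\in(k_0,2k_0]$ satisfy $\phi_{k,R}(\epsilon)\leq N_2$. For each such $k$ there is $\zeta\in\Spec M_h(\epsilon)$ with $|\zeta-iR|\leq Re^{N_2/R}$. By Lemma \ref{l:P}(2),
$$
\lambda=(h^{-2}+2h^{-1}\zeta)^{1/2}=\frac{\pi k}L+\zeta+O(1/k)
$$
is a resonance of $\Ob_\epsilon$. For large $k_0$ it satisfies $\Im\lambda>-N$ and $1<\Re\lambda\leq2\pi k_0/L+O(1)$. A given resonance arises from at most $2+LRe^{N_2/R}$ values of $k$.
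\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ae}]
By \eqref{e:large} there is $\epsilon_0>0$ at which $\nu(\Ob_{\epsilon_0},\gamma)$ is defined. Take any $\ell>\epsilon_0$. Proposition \ref{p:trace} gives a point $z\in\mathcal D$ with $\spr K_z>0$. The measure $\omega_z$ has a positive density on $(0,\ell)$, so Lemma \ref{l:average} shows that $\phi_1<\infty$ almost everywhere on $(0,\ell)$. Since $\ell$ can be taken arbitrarily large, Lemma \ref{l:count} proves (1).

For (2), let $R$ be a positive integer. Almost every $\epsilon\in(0,\ell)$ is a point of approximate continuity of $\phi_R$. The harmonic measure of a subset of $(0,\ell)$ tends to one as we approach one of its density points vertically. Since $\phi_R\geq0$, it follows that
$$
\phi_R(\epsilon)\leq\liminf_{t\downarrow0}\int_{(0,\ell)}\phi_R\,d\omega_{\epsilon+it}
$$
for almost every $\epsilon$. Combining this with Lemma \ref{l:average} and Proposition \ref{p:trace}(2), we obtain
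\begin{equation}
\label{e:sharp}
\phi_R(\epsilon)\leq\nu(\Ob_\epsilon,\gamma)+\frac2{L^2R}\qquad\text{for all }R\in\mathbb N,
\end{equation}
at almost every $\epsilon$ where the right-hand side is defined. Given $N>\nu(\Ob_\epsilon,\gamma)$, choose $\nu(\Ob_\epsilon,\gamma)<N_1<N_2<N$. Lemma \ref{l:count} then applies for all large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
\textbf{Step 1:} Reduction to an open set.

Let $\mathcal B\subset\mathcal X$ consist of the obstacles with a bouncing ball trajectory for which $J=0$ and the form $E$ is non-degenerate. The endpoints of such a trajectory are a non-degenerate critical point of the distance on $\partial\Ob\times\partial\Ob$. So the trajectory persists and varies continuously under small perturbations, and $\mathcal B$ is open.

Every obstacle with a bouncing ball trajectory lies in $\overline{\mathcal B}$. Indeed, pushing the boundary slightly into the obstacle, away from the two endpoints, removes all grazing points. Replacing $S_\pm$ by $S_\pm+tI$ then makes $E$ non-degenerate for all but finitely many $t$. The set $\overline{\mathcal B}\setminus\mathcal B$ is nowhere dense and $\mathcal X$ is second countable. So it suffices to show that each point of $\mathcal B$ has a neighborhood $\mathcal V$ in which \eqref{e:LP} holds on a residual set.

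\noindent\textbf{Step 2:} Density with uniform constants.

Choose an open neighborhood $\mathcal V$ and a number $N_1$ such that throughout $\mathcal V$ the trajectory persists, its length $L$ stays in a compact subset of $(0,\infty)$, and $\nu+2L^{-2}<N_1$. Put $N_2=N_1+1$ and $N=e^{N_2}$. Let $\Ob\in\mathcal V$. By \eqref{e:sharp} and Lemma \ref{l:count} with $R=1$, for almost every small $\epsilon>0$ we have
$$
\limsup_{r\to\infty}\mathcal N_{\Ob_\epsilon}(r,N)/r\geq2c,
$$
where $c>0$ depends only on $\mathcal V$. Since $\Ob_\epsilon\to\Ob$ in $\mathcal X$ as $\epsilon\to0$, each of the sets
$$
\mathcal G_j=\{\Ob\in\mathcal V:\ \mathcal N_\Ob(r,N)>cr\text{ for some }r>j\},\qquad j\in\mathbb N,
$$
is dense in $\mathcal V$.

\noindent\textbf{Step 3:} Openness.

Nearby obstacles are images of one another under compactly supported diffeomorphisms close to the identity. Their scaled Laplacians, pulled back to a fixed domain, are therefore close in $\mathcal L(H^2\cap H_0^1,L^2)$. Isolated eigenvalues of finite multiplicity are stable under such perturbations. The resonances counted by $\mathcal N_\Ob(r,N)$ lie in an open subset of a sector $\arg\lambda>-\theta$ with $\theta<\pi/2$. By the complex scaling theorem, $\Ob\mapsto\mathcal N_\Ob(r,N)$ is lower semicontinuous. Hence each $\mathcal G_j$ is open, and \eqref{e:LP} holds on the residual set $\bigcap_j\mathcal G_j$.
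\end{proof}

\section{Difficulties for general trapping obstacles}
\label{s:difficulties}

Our results fall short of the full conjecture in two ways.

First, Lemma \ref{l:average} controls only an average over $\epsilon$. Nonnegative superharmonic functions that are bounded at an interior point can still tend to infinity at a given boundary point. The argument therefore says nothing about an individual obstacle, and we make no claim that the exceptional sets in Theorems \ref{t:generic} and \ref{t:ae} are empty. The use of Fatou's lemma is also the reason why \eqref{e:LP} has an upper limit rather than a lower one.

Second, the trajectory has to be a segment. Suppose that a closed polygonal trajectory is to remain undamped, so that $\psi''v\cdot v=0$ along each side with direction $v$. Convexity gives $\psi''v=0$, so $\nabla\psi$ is constant on the polygon and $\psi$ is affine on its convex hull. Rays inside the hull are then not damped, and Lemma \ref{l:concentration} is no longer available. Connected obstacles that trap without having a bouncing ball trajectory would need a different deformation.

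\end{document}
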